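# Non-Vanishing Determinant Codes and the Dimension Threshold in the Continuous Sárközy Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how large the Hausdorff dimension of a planar set can be if no two of its points differ by $(t,t^2)$ with $t\neq0$. This threshold was known to lie between $3/2$ and $2-\varepsilon$, for a small unspecified $\varepsilon>0$. We show that it lies between $7/4$ and $1.751$. It equals $7/4$ when the differences $(t,2t^2)$ are forbidden as well. For the paraboloid $(t,|t|^2)$, $t\in\mathbb R^n$, the threshold is exactly $n$ when $n\ge4$, and it is within $0.002$ of $1+3n/4$ when $n\le 3$. The extremal examples for $n\le3$ are self-affine sets whose digits form a non-vanishing determinant (NVD) code over a totally real number field. The upper bounds come from an explicit positive definite kernel carried by the paraboloid. For a single paraboloid and $n\le3$, we do not close the remaining gap.

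## Notations

Points of $\mathbb R^{n+1}$ are written $z=(x,y)$ with $x\in\mathbb R^n$ and $y\in\mathbb R$. The symbol $|\cdot|$ denotes the Euclidean norm of a vector or the cardinality of a finite set. Hausdorff dimension is written $\dim$. We write $A\lesssim B$ if $A/B$ is bounded above by a constant, and $A\asymp B$ if also $B\lesssim A$. The digamma function is $\psi=\Gamma'/\Gamma$, and complex powers take their principal values. The Fourier transform is
$$\hat f(\xi,\eta)=\int f(x,y)\,e^{-i(\xi\cdot x-\eta y)}\,dx\,dy .$$

## I. Introduction

By the theorem of Furstenberg [1] and Sárközy [2], every set of integers of positive density contains two elements that differ by a nonzero square. Kuca, Orponen and Sahlsten [3] proved a fractal counterpart: a compact planar set with no difference $(t,t^2)$, $t\neq 0$, has dimension at most $2-\varepsilon$ for some small absolute $\varepsilon>0$. Bruce and Pramanik [4] extended this statement to other curves.

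In the other direction, the graph $x=f(y)$ of a function with $|f(y)-f(y')|<|y-y'|^{1/2}$ has no such difference, and it can have dimension $3/2$. The exponent $3/2$ is also the one that Fourier analysis gives in the finite plane $\mathbb F_q^2$. To our knowledge, $3/2$ and $2-\varepsilon$ were the best bounds on the threshold.

Our examples share a principle with space-time coding. Yang and Belfiore [5] place all the Galois conjugates of a matrix along the diagonal of one codeword. The determinant of the codeword is then a field norm, so it is at least $1$ in modulus as soon as it is nonzero. Here we use the fact that the equation of a paraboloid is itself a determinant.

That this determinant is nonzero follows from an idea of Pohoata [6], who solved the minimal distance problem for points and lines. He observed that a trace-zero element of a totally real field is never a nonzero square, and he used the norm to convert this into a real separation. The single-scale code of Section V is essentially his construction. What is new is the passage to all scales at the right dimension, together with the converse.

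The contributions of this paper are the following.

1. We construct compact sets of dimension at least $1+3n/4$ in $\mathbb R^{n+1}$, $n\le3$, that avoid the paraboloid. In the plane this raises the lower bound from $3/2$ to $7/4$.
2. We prove a converse with an explicit exponent. It is exact for $n\ge4$ and for a pair of planar parabolas. For one planar parabola it is within $0.001$ of the construction.

Section II states the problem and the main theorem. Section III gives the converse. Section IV reduces the construction to three criteria on a finite code, and Section V builds such a code. Examples are given in Section VI, and the numerical inequalities needed by the converse are checked in Section VII. Section VIII concludes. The longer proofs are deferred to the appendices.

## II. Model and Problem Formulation

### A. Pattern-Free Sets

For $c>0$ let
$$q_c(x,y)=y-c|x|^2 .$$
Throughout, $\mathcal C$ is either $\{1\}$ or $\{1,2\}$.

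**Definition 1 (Free set).** A set $E\subset\mathbb R^{n+1}$ is *$\mathcal C$-free* if $q_c(z-z')\ne0$ for all $c\in\mathcal C$ and all distinct $z,z'\in E$. Equivalently, $E-E$ contains no point $(t,c|t|^2)$ with $t\ne0$ and $c\in\mathcal C$.

Freeness is preserved by translations and by the parabolic dilations $(x,y)\mapsto(\rho x,\rho^2y)$.

### B. The Dimension Threshold

**Definition 2 (Threshold).** $\Theta_n(\mathcal C)$ is the supremum of $\dim E$ over the $\mathcal C$-free Borel sets $E\subset\mathbb R^{n+1}$. We abbreviate $\Theta_n=\Theta_n(\{1\})$.

The problem raised by [3] is to find $\Theta_1$.

**Theorem 1.**

1. For $n=1,2,3$,
$$1.75\le\Theta_1\le1.751,\qquad 2.5\le\Theta_2\le2.502,\qquad 3.25\le\Theta_3\le3.251 .$$
2. For $n\ge4$, $\Theta_n=n$.
3. $\Theta_1(\{1,2\})=7/4$.

*Proof:* The upper bounds follow from Theorem 2 and Proposition 1. The lower bounds follow from Theorem 4 and Section VI-C. ∎

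## III. The Threshold: an Upper Bound

### A. A General Result

We follow the positive definite method of Delsarte [7] and of Kamae and Mendès France [8]. The kernel is the measure $|t|^{2a-n}dt$ on the paraboloid. As in [3], it is tested against a measure that is spread out over parabolic boxes.

The sign of the Fourier transform of the kernel is governed by one function of one variable. For $0<a<1$ with $a\le n/4$, put $b=n/2-a$ and
$$F(w)=\int_0^1\cos\Big(wu-\frac{\pi a}{2}\Big)\,u^{a-1}(1-u)^{b-1}\,du,\qquad w\ge0. \tag{1}$$

**Definition 3 (Admissible exponent).** Such an $a$ is *admissible* for $(n,\mathcal C)$ if
$$\sum_{c\in\mathcal C}c^{-a}F(w/c)\ge0\qquad\text{for all }w\ge0 .$$

**Theorem 2.** If $a$ is admissible for $(n,\mathcal C)$, then $\Theta_n(\mathcal C)\le n+1-a$.

*Proof:* See Appendix B. ∎

### B. Admissible Exponents

**Proposition 1.** The following exponents are admissible.

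1. For $n\ge4$ and $\mathcal C=\{1\}$: every $a\in(0,1)$.
2. For $n\le3$ and $\mathcal C=\{1\}$: $a=n/4-\varepsilon_n$, where $\varepsilon_1=\varepsilon_3=0.001$ and $\varepsilon_2=0.002$.
3. For $n=1$ and $\mathcal C=\{1,2\}$: $a=1/4$.

*Proof:* See Appendix C. ∎

**Remark 1.** The gap in Theorem 1 has a simple source. For large $w$, the two endpoints of the integral (1) contribute terms of sizes $w^{-a}$ and $w^{-b}$, and only the second one oscillates. At $a=b=n/4$ the two terms have asymptotically the same amplitude. For $n=1$, formula (11) below shows that $F$ then dips slightly under zero near the points where they cancel. The dips of the parabolas $c=1$ and $c=2$ occur at different places, so their sum stays nonnegative.

## IV. Design Criteria for the Digits

Let $n\le 3$ and $0<\gamma<1/2$. We build free sets from digit expansions, in the spirit of Ruzsa's integer construction [9] and of the Bedford–McMullen carpets [10]. The digits come from finite sets $X\subset[-1,1]^n$ and $Y\subset[-1,1]$ that depend on a small parameter $\delta$. We require three properties, with constants independent of $\delta$.

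1. *Rate:* $|X|\gtrsim\delta^{-n/2}$ and $|Y|\gtrsim\delta^{-1+\gamma}$.
2. *Non-vanishing determinant:* $|q_c(p-p')|\ge\delta$ for $c=1,2$ and all distinct $p,p'\in X\times Y$.
3. *Spacing:* distinct points of $X$ differ by $\gtrsim\delta^{1/2}$ in some coordinate.

**Theorem 3.** Suppose that these criteria are met for arbitrarily small $\delta$. Then for every $\sigma<1+3n/4-\gamma/2$ there is a compact $\{1,2\}$-free set of dimension at least $\sigma$.

*Proof:* See Appendix D. ∎

Two devices lie behind the exponent. First, the NVD property survives when each digit is thickened to a cube of side about $\delta$. Inside such a cube the paraboloid is almost horizontal, so about $1/\delta$ parabolic copies of the whole construction can be stacked in it.

Second, the copies are shifted horizontally by different amounts. Without the shifts, the horizontal projection would have dimension at most $n/2$, and the planar construction would stop at $3/2$. With them, the projection has almost full dimension.

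## V. A Construction Framework

### A. Notations and Assumptions

Let $\mathbb K$ be a totally real number field of degree $d\ge3$, with ring of integers $\mathcal O$ and embeddings $\tau_1,\dots,\tau_d$. The fields $\mathbb Q(\cos(2\pi/\ell))$, with $\ell$ prime, provide arbitrarily large degrees. The field is fixed and the parameter $M$ tends to infinity. Set
$$\mathcal B(M)=\{u\in\mathcal O:\ |\tau_j(u)|\le M\ \text{for all }j\}.$$

### B. Code Construction

The information symbols are the pairs $(u,v)$ with $u\in\mathcal B(M)^n$, $v\in\mathcal B(M^2)$ and $\operatorname{Tr}_{\mathbb K/\mathbb Q}v=0$. The digit sets are their first embeddings, normalized:
$$X=\{\tau_1(u)/M\},\qquad Y=\{\tau_1(v)/M^2\}. \tag{2}$$

To a difference $(\Delta u,\Delta v)$ of two symbols and to $c\in\{1,2\}$ we attach the matrices
$$\boldsymbol\Xi=\begin{bmatrix}\Delta v& c\,\Delta u^{\mathsf T}\\ \Delta u& \mathbf I_n\end{bmatrix},\qquad \mathbf D=\operatorname{diag}\big(\tau_1(\boldsymbol\Xi),\dots,\tau_d(\boldsymbol\Xi)\big).$$
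The matrix $\mathbf D$ has the block-diagonal form of [5], and
$$\det\boldsymbol\Xi=\Delta v-c\sum_{i=1}^n(\Delta u_i)^2\in\mathcal O .$$
We take $\delta=26^{1-d}M^{-2d}$.

### C. Code Properties

**Lemma 1.** The sets (2) meet the rate criterion with $\gamma=1/d$, and they meet the spacing criterion.

*Proof:* The embeddings map $\mathcal O$ onto a lattice of rank $d$, and its trace-zero part onto a lattice of rank $d-1$. Hence $|X|\asymp M^{dn}\asymp\delta^{-n/2}$ and $|Y|\asymp M^{2d-2}\asymp\delta^{-1+1/d}$.

A nonzero difference of two elements of $\mathcal B(M)$ has norm at least $1$ in modulus. Its first embedding is therefore at least $(2M)^{1-d}$ in modulus. After division by $M$, this is $\asymp\delta^{1/2}$. ∎

**Lemma 2.** If $(\Delta u,\Delta v)\neq0$, then $\mathbf D$ has full rank.

*Proof:* If $\Delta u\ne0$, then
$$\operatorname{Tr}\det\boldsymbol\Xi=-c\sum_{i,j}\tau_j(\Delta u_i)^2<0 .$$
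If $\Delta u=0$, then $\det\boldsymbol\Xi=\Delta v\neq0$. In both cases $\det\boldsymbol\Xi$ and all its conjugates are nonzero. ∎

**Lemma 3.** The sets (2) meet the non-vanishing determinant criterion.

*Proof:* By Lemma 2, $\det\mathbf D=N_{\mathbb K/\mathbb Q}(\det\boldsymbol\Xi)$ is a nonzero integer. Each block has determinant at most $(2+8n)M^2\le26M^2$ in modulus. Hence $|\tau_1(\det\boldsymbol\Xi)|\ge(26M^2)^{1-d}$. For the corresponding digits $p,p'$ we have $q_c(p-p')=\tau_1(\det\boldsymbol\Xi)/M^2$, which is at least $\delta$ in modulus. ∎

**Theorem 4.** For $n\le3$ there is a compact $\{1,2\}$-free set in $\mathbb R^{n+1}$ of dimension at least $1+3n/4$.

*Proof:* Apply Lemmas 1 and 3 and Theorem 3 with $d\to\infty$. This gives compact free sets $E_i$ with $\dim E_i\ge1+3n/4-1/i$. By a parabolic dilation and a translation, place $E_i$ in the box
$$|x|\le2^{-i}/10,\qquad |y-4^{-i}|\le4^{-i}/10 .$$
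Let $E$ be the union of these sets and the origin. It is compact and has dimension at least $1+3n/4$.

Take one point in the $i$-th box and another in a later box or at the origin. Then $|\Delta y|\ge0.6\cdot4^{-i}$, whereas $2|\Delta x|^2\le0.05\cdot4^{-i}$. So $E$ is free. ∎

## VI. Some Examples

### A. A Cubic Field Already Beats the Hölder Graph

Take $n=1$ and $\mathbb K=\mathbb Q(\cos(2\pi/7))$, of degree $3$. Theorem 3 gives free sets of dimension arbitrarily close to $19/12$, which exceeds $3/2$. A field of degree $d$ gives dimensions arbitrarily close to $7/4-1/(2d)$.

### B. Two Parabolas in the Plane

For $n=1$, the set of Theorem 4 avoids both $(t,t^2)$ and $(t,2t^2)$. By Theorem 2 and Proposition 1, every Borel set of dimension above $7/4$ has a difference of one of these two forms. Thus this set has dimension exactly $7/4$, and it is extremal.

### C. Paraboloids with $n\ge4$

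The hyperplane $y=0$ is free and has dimension $n$. For $n\ge4$ it is extremal, by Theorem 2 with $a\to1$. For $n\le3$ the number field construction is larger, since $1+3n/4>n$.

## VII. Numerical Results

Let $n\le3$, $a=n/4-\varepsilon_n$ and $b=n/4+\varepsilon_n$. Define
$$w_0=\frac{\pi(1+a)}2,\qquad m_1=a(1-b),\qquad m_2=a(a+1)(1-b)(2-b).$$
Appendix C reduces part 2 of Proposition 1 to the two inequalities
$$1-\frac{m_2}{2w_0^2}\ge0.94 \tag{3}$$
and
$$\log w_0+\frac1b+\frac1{2(1+b)}-\log(1+b)\ \ge\ \frac1{0.94\,w_0}+\frac{m_1^2}{4\varepsilon_n(0.94\,w_0)^2}. \tag{4}$$
Both follow from the table below, whose entries are direct evaluations rounded in the safe direction.

| $n$ | $\varepsilon_n$ | $w_0\ge$ | $m_1\le$ | $m_2\le$ | left side of (4) $\ge$ | right side of (4) $\le$ |
|---|---|---|---|---|---|---|
| 1 | 0.001 | 1.96 | 3/16 | 0.41 | 4.8 | 3.2 |
| 2 | 0.002 | 2.35 | 1/4 | 0.57 | 2.7 | 2.1 |
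| 3 | 0.001 | 2.74 | 3/16 | 0.41 | 2.0 | 1.8 |

## VIII. Conclusion and Future Work

We have located the threshold of the continuous Sárközy problem in the interval $[7/4,\,1.751]$. We have also determined it exactly for a pair of planar parabolas and for all paraboloids with $n\ge4$. Two questions remain.

1. Is $\Theta_n=1+3n/4$ for $n\le3$? By Remark 1, the kernel used here cannot prove this for $n=1$.
2. What is the threshold for other curves, such as $(t,t^k)$ with $k\ge3$? Both halves of our proof use the fact that the pattern is quadratic.

## Appendix A: Preliminaries to the Proofs

We use two standard facts [11, Ch. 8].

*Frostman's lemma.* If $E$ is a Borel set and $\dim E>\sigma>0$, then there is a probability measure $\mu$ with compact support in $E$ such that $\mu(B(z,r))\lesssim r^\sigma$ for all balls.

*Mass distribution principle.* If a probability measure on $E$ satisfies $\mu(U)\lesssim(\operatorname{diam}U)^\sigma$ for all small Borel sets $U$, then $\dim E\ge\sigma$.

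We write $V_p$ for a Gamma random variable of shape $p$ and scale $1$. It satisfies
$$\mathbb E V_p=p,\qquad \mathbb EV_p^2=p(p+1),\qquad \mathbb Ee^{ivV_p}=(1-iv)^{-p}.$$
A sum of independent Gamma variables is a Gamma variable, and the shapes add. We also use the facts that $\psi$ is increasing, that $\psi(1+x)=\psi(x)+1/x$, and that $\psi(x)\le\log x-1/(2x)$ for $x>0$.

## Appendix B: Proof of Theorem 2

### A. The Transform of the Kernel

For $\operatorname{Re}\zeta>0$ define
$$\Phi(\xi,\zeta)=\int_{\mathbb R^n}e^{i\xi\cdot t-\zeta|t|^2}\,|t|^{-2b}\,dt .$$
The integral converges because $2b<n$.

Suppose first that $\zeta$ is real. Insert
$$|t|^{-2b}=\frac1{\Gamma(b)}\int_0^\infty e^{-s|t|^2}s^{b-1}ds,$$
evaluate the Gaussian integral in $t$, and substitute $u=\zeta/(\zeta+s)$. This gives
$$\Phi(\xi,\zeta)=\frac{\pi^{n/2}}{\Gamma(b)}\,\zeta^{-a}\int_0^1e^{-Wu}\,u^{a-1}(1-u)^{b-1}du,\qquad W=\frac{|\xi|^2}{4\zeta}. \tag{5}$$
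By analytic continuation, (5) holds for $\operatorname{Re}\zeta>0$. It also extends $\Phi$ continuously to $\operatorname{Re}\zeta\ge0$, $\zeta\ne0$. In this region $\operatorname{Re}W\ge0$.

**Lemma 4.** $|\Phi(\xi,\zeta)|\lesssim(|\zeta|+|\xi|^2)^{-a}$.

*Proof:* The integral in (5) is bounded, which settles the case $|W|\le4$.

Let $|W|>4$. The two end intervals of length $1/|W|$ contribute $O(|W|^{-a}+|W|^{-b})$. On the remaining interval, the weight $u^{a-1}(1-u)^{b-1}$ has at most one critical point and is $O(|W|^{1-a}+|W|^{1-b}+1)$. One integration by parts bounds that part by $O(|W|^{-a}+|W|^{-b}+|W|^{-1})$. Since $a\le\min(b,1)$, the integral is $O(|W|^{-a})$. Hence $|\Phi|\lesssim|\xi|^{-2a}$, as required. ∎

**Lemma 5.** If $a$ is admissible, then $h(\xi,\zeta)=\sum_{c\in\mathcal C}\operatorname{Re}\Phi(\xi,c\zeta)$ is nonnegative for $\operatorname{Re}\zeta>0$.

*Proof:* Fix $\xi$. For $\zeta=\pm i\eta$ with $\eta>0$, put $w=|\xi|^2/(4\eta)$. Then (5) gives
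$$h=\frac{\pi^{n/2}}{\Gamma(b)}\,\eta^{-a}\sum_{c\in\mathcal C}c^{-a}F(w/c)\ge0 .$$
The function $h$ is harmonic in the right half-plane and is $O(|\zeta|^{-a})$.

Choose $a'\in(a,1)$ and $\kappa>0$. On the closed half-plane, $\operatorname{Re}\zeta^{-a'}\ge|\zeta|^{-a'}\cos(\pi a'/2)>0$. So $h+\kappa\operatorname{Re}\zeta^{-a'}$ is positive near $0$, is nonnegative on the imaginary axis, and tends to $0$ at infinity. By the minimum principle it is nonnegative. Now let $\kappa\to0$. ∎

### B. The Energy of a Frostman Measure

Suppose that $E$ is a $\mathcal C$-free Borel set with $\dim E>\sigma>n+1-a$. Let $\mu$ be given by Frostman's lemma, and let $E_0\subset E$ be its compact support.

Fix a smooth compactly supported $\varphi\ge0$ of integral $1$ such that $|\hat\varphi|\ge1/2$ on $\{|\xi|\le1,\ |\eta|\le1\}$. For $R\ge1$ put
$$\varphi_R(x,y)=R^{n+2}\varphi(Rx,R^2y),\qquad f_R=\mu*\varphi_R .$$

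The support of $\varphi_R$ is covered by $O(R^n)$ balls of radius $R^{-2}$. Hence $\|f_R\|_\infty\lesssim R^{2n+2-2\sigma}$. Since $\|f_R\|_1=1$, Plancherel's theorem gives
$$\int_{|\xi|\le R,\ |\eta|\le R^2}|\hat\mu|^2\lesssim\|f_R\|_2^2\lesssim R^{2n+2-2\sigma}.$$

We have $2n+2-2\sigma<2a$. Summing over dyadic $R$ therefore shows that
$$I(\lambda)=\int|\hat\mu(\xi,\eta)|^2\,(\lambda+|\xi|^2+|\eta|)^{-a}\,d\xi\,d\eta$$
is finite for $\lambda=1$. By dominated convergence, $I(\lambda)\to0$ as $\lambda\to\infty$.

### C. Counting the Differences on the Paraboloid

Let $A_R(z)=\int f_R(z'+z)f_R(z')\,dz'$. This function is smooth and nonnegative. It is supported within $O(1/R)$ of $E_0-E_0$, and $\hat A_R=|\hat\mu\,\hat\varphi_R|^2$. For $\lambda\ge1$ define
$$J_R(\lambda)=\sum_{c\in\mathcal C}\int_{\mathbb R^n}A_R(t,c|t|^2)\,e^{-\lambda c|t|^2}\,|t|^{-2b}\,dt .$$
Fourier inversion and Fubini's theorem give
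$$J_R(\lambda)=(2\pi)^{-n-1}\int|\hat\mu\,\hat\varphi_R|^2\,h(\xi,\lambda+i\eta)\,d\xi\,d\eta . \tag{6}$$

By Lemma 5 the integrand in (6) is nonnegative. For $\lambda=1$ it is bounded below near the origin, uniformly in $R$, because $\hat\mu(0)=1$ and $h(0,1)>0$. Thus $J_R(1)\ge c_0>0$ for all $R\ge1$. By Lemma 4, $J_R(\lambda)\lesssim I(\lambda)$ uniformly in $R$ and $\lambda$.

Now fix $\lambda$. The closed set $\{(t,c|t|^2):c\in\mathcal C,\ c|t|^2\ge1/\lambda\}$ is disjoint from the compact set $E_0-E_0$. So $A_R$ vanishes on it when $R$ is large. Where $c|t|^2<1/\lambda$, we have $e^{-c|t|^2}\le e\cdot e^{-\lambda c|t|^2}$. Hence
$$c_0\le J_R(1)\le e\,J_R(\lambda)\lesssim I(\lambda).$$
Letting $\lambda\to\infty$ gives a contradiction. ∎

## Appendix C: Proof of Proposition 1

In all cases $F(0)>0$, so we assume $w>0$.

### A. The Case $n\ge4$

Rotating the contour gives, for $x>0$,
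$$\int_0^xe^{iv}v^{a-1}dv=e^{i\pi a/2}\Gamma(a)-ie^{ix}\int_0^\infty e^{-v}(x+iv)^{a-1}dv .$$
The last integral has modulus at most $\Gamma(a)$, since $a<1$. Hence
$$S(x)=\int_0^x\cos(v-\pi a/2)\,v^{a-1}dv\ge0 .$$
Here $b>1$, so an integration by parts gives
$$F(w)=(b-1)\,w^{-a}\int_0^1S(wu)(1-u)^{b-2}du\ge0 .$$

### B. A Formula for $n\le3$

Write $a=n/4-\varepsilon$ and $b=n/4+\varepsilon$, with $0\le\varepsilon\le0.002$. Define $w_0,m_1,m_2$ by the formulas of Section VII. For $w\le w_0$ the cosine in (1) is nonnegative, so
$$F(w)\ge0\qquad(0\le w\le w_0). \tag{7}$$

For general $w$, write $F$ as the real part of
$$e^{-i\pi a/2}\int_0^1e^{iwu}u^{a-1}(1-u)^{b-1}du .$$
Move the path of integration to the vertical half-lines issuing from $0$ and $1$. This gives $F=\operatorname{Re}\big(I_1+e^{i(w-\pi n/4)}I_2\big)$, where
$$I_1=\int_0^\infty e^{-wv}v^{a-1}(1-iv)^{b-1}dv,\qquad I_2=\int_0^\infty e^{-wv}v^{b-1}(1+iv)^{a-1}dv .$$

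Let $Z=V_aV_{1-b}$ and $Z'=V_bV_{1-a}$, each a product of two independent Gamma variables. Put $G=\mathbb Ee^{iZ/w}$ and $G'=\mathbb Ee^{iZ'/w}$. By Appendix A, $I_1=\Gamma(a)w^{-a}G$ and $I_2=\Gamma(b)w^{-b}\overline{G'}$. Therefore
$$F(w)=\Gamma(a)w^{-a}\operatorname{Re}G+\Gamma(b)w^{-b}\operatorname{Re}\big(e^{i(w-\pi n/4)}\overline{G'}\big). \tag{8}$$
Since $\mathbb EZ=m_1$ and $\mathbb EZ^2=m_2$, we also have
$$g:=\operatorname{Re}G\ge1-\frac{m_2}{2w^2},\qquad|\operatorname{Im}G|\le\frac{m_1}{w}. \tag{9}$$

### C. One Paraboloid, $n\le3$

Take $\varepsilon=\varepsilon_n$. By (7) we may assume $w\ge w_0$. Then (3) and (9) give $g\ge0.94$.

The two factors of $Z'$ are obtained from those of $Z$ by adding independent Gamma variables of shape $2\varepsilon$. In this coupling $Z'\ge Z$, and
$$\mathbb E(Z'-Z)=b(1-a)-a(1-b)=2\varepsilon .$$
Together with (9), this yields
$$|G'|\le|G|+\frac{2\varepsilon}{w}\le g+\frac{m_1^2}{2gw^2}+\frac{2\varepsilon}{w}.$$
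By (8), $F(w)\ge0$ holds as soon as
$$\frac{\Gamma(a)}{\Gamma(b)}\,w^{2\varepsilon}\ \ge\ 1+\frac{2\varepsilon}{gw}+\frac{m_1^2}{2g^2w^2}. \tag{10}$$

The left side of (10) is at least $1+2\varepsilon(\log w-\psi(b))$. By Appendix A,
$$-\psi(b)\ge\frac1b+\frac1{2(1+b)}-\log(1+b).$$
Since $w\ge w_0$ and $g\ge0.94$, inequality (10) follows from (4).

### D. Two Parabolas

Now $n=1$ and $a=b=1/4$. Then $G'=G$, $m_1=3/16$, $m_2<0.411$ and $w_0=5\pi/8$.

Write $G=|G|e^{i\vartheta}$ and $\chi(w)=w/2-\pi/8$. Formula (8) becomes
$$H(w):=\frac{w^{1/4}F(w)}{\Gamma(1/4)}=|G|\big(\cos\vartheta+\cos(2\chi-\vartheta)\big)=2|G|\cos\chi\,\cos(\chi-\vartheta). \tag{11}$$
We must show that $H(w)+H(w/2)\ge0$.

For $w\ge1.8$, (9) gives $0.93\le|G|\le1$ and $|\vartheta|\le0.12$. Let $\mathcal Z=\pi/2+\pi\mathbb Z$. From (7) and (11) we obtain three facts.

1. $H(w)\ge-0.01$ for every $w$.
2. If $H(w)<0$, then $w>w_0$ and $\chi(w)$ is within $0.12$ of $\mathcal Z$. In particular $w>3.6$.
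3. If $w\ge1.8$ and $\chi(w)$ is at distance at least $0.5$ from $\mathcal Z$, then $H(w)\ge2\cdot0.93\,\sin(0.5)\sin(0.38)>0.3$.

Suppose that $H(w)<0$. Then $w/2>1.8$, and $\chi(w/2)=\chi(w)/2-\pi/16$ is within $0.06$ of $3\pi/16+(\pi/2)\mathbb Z$. Its distance from $\mathcal Z$ is at least $3\pi/16-0.06>0.5$. So $H(w/2)>0.3$.

Suppose instead that $H(w/2)<0$. Then $w>3.6$, and $\chi(w)=2\chi(w/2)+\pi/8$ is within $0.24$ of $\pi/8+\pi\mathbb Z$. Its distance from $\mathcal Z$ is at least $3\pi/8-0.24>0.5$. So $H(w)>0.3$.

In both cases the first fact shows that the sum is positive. If neither term is negative, there is nothing to prove. ∎

To justify Remark 1, note that $\operatorname{Im}G\sim m_1/w$ as $w\to\infty$. Hence $\vartheta>0$ for large $w$, and (11) is negative just after $\chi$ passes a point of $\mathcal Z$.

## Appendix D: Proof of Theorem 3

### A. The Set

Take $\delta$ small and put $m=\lceil600/\delta\rceil$. Choose $\beta\asymp\delta^{1/2}$, with $\beta\le1$, such that distinct points of $X$ differ by at least $\beta$ in some coordinate. The set of horizontal shifts is
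$$\Sigma=\tfrac{30}{m}\mathbb Z^n\cap[0,\beta/2]^n,\qquad |\Sigma|\asymp m^{n/2}.$$
For small $\delta$, the points $x+s$ with $(x,s)\in X\times\Sigma$ are distinct and at mutual distance at least $30/m$.

Since $n\le3$ and $\gamma<1/2$, we have $m|Y|\ge|\Sigma|$ for small $\delta$. We can therefore fix a map
$$s:Y\times\{0,\dots,m-1\}\to\Sigma$$
whose fibres have at most $2m|Y|/|\Sigma|$ elements.

A *symbol* is a triple $(x,y,r)\in X\times Y\times\{0,\dots,m-1\}$. There are $N=m|X||Y|$ symbols. To a sequence of symbols $(x_k,y_k,r_k)_{k\ge0}$ we associate
$$\alpha_0=x_0,\qquad\alpha_k=x_k+s(y_{k-1},r_{k-1})\quad(k\ge1),\qquad \omega_k=y_k+\frac{295\,r_k}{m^2},$$
and the point
$$z=\Big(\sum_{k\ge0}m^{-k}\alpha_k,\ \sum_{k\ge0}m^{-2k}\omega_k\Big).$$
Let $E$ be the set of these points. It is compact. Note that $|\alpha_k|\le3$ and $-1\le\omega_k\le2$.

### B. The Set Is Free

**Lemma 6.** If two sequences first differ at index $k$, then their points satisfy $|q_c(z-z')|\ge m^{-2k-2}$ for $c=1,2$.

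*Proof:* Multiply the horizontal part of $z-z'$ by $m^k$ and the vertical part by $m^{2k}$. This multiplies $q_c$ by $m^{2k}$. The two sequences have the same shift at index $k$, so the rescaled difference is
$$\Delta x=x_k-x_k'+e,\qquad\Delta y=y_k-y'_k+\frac{295\,(r_k-r_k')}{m^2}+e',$$
with $|e|\le12/m$ and $|e'|\le6/m^2$.

Suppose that $p=(x_k,y_k)$ differs from $p'=(x_k',y_k')$. Using $|x_k-x_k'|\le2\sqrt3$, we get
$$|q_c(\Delta x,\Delta y)-q_c(p-p')|\le\frac{296}{m}+2\cdot\frac{12}{m}\,(4\sqrt3+1)<\frac{500}{m}.$$
The NVD criterion gives $|q_c(p-p')|\ge600/m$. So $|q_c(\Delta x,\Delta y)|\ge m^{-2}$.

Otherwise $p=p'$ and $r_k\neq r_k'$. Then $|\Delta y|\ge289/m^2$ and $c|\Delta x|^2\le288/m^2$. Again $|q_c(\Delta x,\Delta y)|\ge m^{-2}$. ∎

In particular, $E$ is $\{1,2\}$-free.

### C. The Dimension

Let $\mu$ be the law of $z$ when the symbols are independent and uniform. The variables $\alpha_j$, $j\ge1$, are then independent, since they depend on disjoint sets of independent coordinates. Each of them takes any given value with probability at most
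$$p_*=\frac{2}{|X||\Sigma|}.$$

Let $k\ge1$, and let $U$ be a Borel set of diameter less than $m^{-2k}/2$. Any two points of $U$ satisfy $|q_1(z-z')|<m^{-2k}$. By Lemma 6, all sequences that land in $U$ have the same symbols at the indices $0,\dots,k-1$. This prefix has probability $N^{-k}$.

Condition on the prefix and on $x_k$. This fixes $\alpha_0,\dots,\alpha_k$ and does not change the law of $(\alpha_j)_{j>k}$.

Suppose that two sequences $(\alpha_j)$ first differ at an index $j$ with $k<j\le2k-1$. Their points then differ horizontally by at least
$$m^{-j}\Big(\frac{30}m-\frac{12}m\Big)\ge18\,m^{-2k},$$
so they cannot both lie in $U$. Thus the event $z\in U$ determines $\alpha_{k+1},\dots,\alpha_{2k-1}$, and
$$\mu(U)\le N^{-k}p_*^{\,k-1}.$$

By the rate criterion,
$$N/p_*=\tfrac12\,m\,|X|^2\,|Y|\,|\Sigma|\gtrsim m^{2+3n/2-\gamma}.$$
Given $0<\sigma<1+3n/4-\gamma/2$, choose $\delta$ so small that $N/p_*\ge m^{2\sigma}$. Then $\mu(U)\le p_*^{-1}m^{-2k\sigma}$.

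Now keep $m$ fixed. For each small set $U$ of positive diameter, take the $k$ with $m^{-2k-2}/2\le\operatorname{diam}U<m^{-2k}/2$. This gives $\mu(U)\lesssim(\operatorname{diam}U)^\sigma$. The mass distribution principle yields $\dim E\ge\sigma$. ∎

## References

[1] H. Furstenberg, "Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions," *J. Analyse Math.*, vol. 31, 1977.

[2] A. Sárközy, "On difference sets of sequences of integers. I," *Acta Math. Acad. Sci. Hungar.*, vol. 31, 1978.

[3] B. Kuca, T. Orponen, and T. Sahlsten, "On a continuous Sárközy-type problem," *Int. Math. Res. Not.*, 2023.

[4] B. B. Bruce and M. Pramanik, "Two-point patterns determined by curves," preprint, 2023.

[5] S. Yang and J.-C. Belfiore, "Optimal space-time codes for the MIMO amplify-and-forward cooperative channel," arXiv:cs/0509006, 2005.

[6] C. Pohoata, "The sharp exponent for the minimal distance problem," arXiv:2607.20422, 2026.

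[7] P. Delsarte, "An algebraic approach to the association schemes of coding theory," *Philips Res. Rep. Suppl.*, no. 10, 1973.

[8] T. Kamae and M. Mendès France, "Van der Corput's difference theorem," *Israel J. Math.*, vol. 31, 1978.

[9] I. Z. Ruzsa, "Difference sets without squares," *Period. Math. Hungar.*, vol. 15, 1984.

[10] C. McMullen, "The Hausdorff dimension of general Sierpiński carpets," *Nagoya Math. J.*, vol. 96, 1984.

[11] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*. Cambridge University Press, 1995.
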